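\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imaginary}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hess}{Hess}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Special Lagrangian surfaces minimize the Solomon functional}
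\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a special Lagrangian in a Ricci-flat K3 surface or a flat four-torus is the unique global minimizer of the Solomon functional among the positive Lagrangians in its Hamiltonian isotopy class. Moreover, the functional dominates a squared Wasserstein distance to the special Lagrangian. These results follow from a convexity inequality that holds for any two Hamiltonian isotopic positive Lagrangians, whether or not a geodesic joins them. Dually, the functional is a first order term plus the mass of a positive current, which takes the place of a global special Lagrangian webbing. The proof expresses the functional through determinants of Floer continuation maps, averaged over the hyperplane sections of a hyperk\"ahler rotation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setting}
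Let $(X,\omega,J,\Omega)$ be a closed connected Calabi-Yau surface with Ricci-flat K\"ahler metric $g$. So, $X$ is a K3 surface or a torus. Write $\Omega=\alpha+i\beta$, scaled so that $\alpha^2=\beta^2=\omega^2$. All Lagrangians in this paper are closed, connected, oriented and embedded. The \emph{phase} $\theta$ of a Lagrangian $\Lambda$ is defined by $\Omega|_\Lambda=e^{i\theta}\vol_\Lambda$. One calls $\Lambda$ \emph{positive} if $\alpha|_\Lambda>0$, \emph{special} if $\theta\equiv0$, and \emph{imaginary special} if $\theta\equiv\pi/2$. The metric $g$ is K\"ahler for a second complex structure $K$, with K\"ahler form $\beta$ and holomorphic symplectic form $\omega+i\alpha$. Imaginary special Lagrangians are the same as smooth $K$-holomorphic curves.

An \emph{exact isotopy} is a path of Lagrangians $(\Lambda_t)_{t\in[0,1]}$ together with functions $h_t:\Lambda_t\to\R$ such that the velocity $v$ of the path satisfies $i_v\omega|_{\Lambda_t}=dh_t$. Equivalently, the path is induced by a Hamiltonian flow on $X$. For an exact isotopy and a closed $2$-form $\gamma$, put
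\[
\CC_\gamma=\int_0^1\!\!\int_{\Lambda_t}h_t\gamma\,dt,\qquad
c_-=\int_0^1\min h_t\,dt,\qquad c_+=\int_0^1\max h_t\,dt.
\]
The difference $c_+-c_-$ is the Hofer length. When $\int_{\Lambda_0}\beta=0$, the number $\CC=\CC_\beta$ is unchanged by adding constants to the $h_t$. This is the \emph{Solomon functional}, introduced in~\cite{Sol13}. Its critical points among positive Lagrangians are the special Lagrangians.

Solomon~\cite{Sol13,Sol14} showed that an exact isotopy class of positive Lagrangians carries a Riemannian metric of non-positive curvature, and that $\CC$ is convex along its geodesics. If any two points were joined by a geodesic, special Lagrangians would therefore be global minima of $\CC$. This is the basis of the variational approach to the Thomas-Yau conjecture~\cite{TY02,Sol14,Li22}. However, geodesics have been constructed only under symmetry~\cite{SY17}, by perturbation~\cite{SYcyl}, or in a weak sense for graphs~\cite{RS17}, and locally near intersection points~\cite{SYweb}.

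Solomon and Yuval~\cite{SYcyl} convert a geodesic into a family of imaginary special Lagrangian cylinders $Z_c$, swept out by the level sets $\{h_t=c\}$. In~\cite{SYweb} they construct such families, called webbings, near intersection points of index zero, and ask when they extend globally. Kapota and Solomon~\cite{KS26} formulate conjectures on continuing webbings through singularities, and treat complex dimension one. By a different route, Li~\cite[Proposition~3.40]{Li22} shows that exact special Lagrangians in Stein manifolds minimize $\CC$, assuming two hypotheses on moduli spaces of holomorphic strips, automatic transversality and a positivity condition.

\subsection{Statement of results}
We prove global minimization for Calabi-Yau surfaces with no hypotheses of this kind. For a positive Lagrangian $\Lambda$, let $\mu_\Lambda$ denote the measure on $X$ given by $\alpha|_\Lambda$. For measures $\mu,\nu$ of equal mass, the squared Wasserstein distance $W_2(\mu,\nu)^2$ is the infimum of $\int\operatorname{dist}_g^2$ over their couplings.

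\begin{thm}\label{thm:min}
Let $\Lambda_0\subset X$ be a special Lagrangian. The value of $\CC$ on an exact isotopy from $\Lambda_0$ to $\Lambda$ depends only on $\Lambda$. Denote it by $\CC(\Lambda)$.
\begin{enumerate}[(a)]
\item\label{it:min} If the phase of $\Lambda$ omits the value $\pi$, in particular if $\Lambda$ is positive, then $\CC(\Lambda)\ge0$. Equality holds only for $\Lambda=\Lambda_0$.
\item\label{it:tal} There is a constant $c=c(X,\Lambda_0)>0$ such that for all positive $\Lambda$,
\[
\CC(\Lambda)\ge c\,W_2(\mu_\Lambda,\mu_{\Lambda_0})^2.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The genus of $\Lambda_0$ and the periods of $X$ are arbitrary, and the isotopy may leave the positive Lagrangians. After a rotation of $\Omega$, part~\ref{it:min} also compares a Lagrangian of any constant phase in $(-\pi/2,\pi/2)$ with all positive Lagrangians in its class. Part~\ref{it:tal} has the form of Talagrand's inequality~\cite{Tal96}.
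\end{rem}

Theorem~\ref{thm:min} follows from an inequality that makes no reference to special Lagrangians. For a $2$-form $\gamma$ on an oriented surface, write $\gamma=\gamma_+-\gamma_-$ for the decomposition into positive and negative parts. Call a Lagrangian $\Lambda$ \emph{$\gamma$-admissible} if $\alpha|_\Lambda>0$ at every point where $\gamma|_\Lambda$ vanishes. A positive Lagrangian is $\gamma$-admissible for all $\gamma$. A Lagrangian is $\beta$-admissible exactly when its phase omits $\pi$.

\begin{thm}\label{thm:convex}
Let $\gamma$ be a K\"ahler form for $K$. For every exact isotopy $(\Lambda_t)_t$ such that $\Lambda_1$ is $\gamma$-admissible,
\begin{equation}\label{eq:convex}
\CC_\gamma\ \ge\ c_-\int_{\Lambda_0}\gamma_+-c_+\int_{\Lambda_0}\gamma_-.
\end{equation}
In particular, if $\int_{\Lambda_0}\beta=0$ and $\Lambda_1$ is positive, then
\begin{equation}\label{eq:hofer}
\CC\ \ge\ -\frac12(c_+-c_-)\int_{\Lambda_0}|\imaginary\Omega|.
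\end{equation}
\end{thm}

Inequality~\eqref{eq:hofer} is a Lagrangian counterpart of Chen's inequality for the K-energy~\cite{Che09}, with Hofer length in place of Mabuchi distance. To see why it expresses convexity, suppose $(\Lambda_t)_t$ is a geodesic. Then Taylor's formula and Solomon's second variation formula give
\[
\CC_\gamma=\int_{\Lambda_0}h_0\gamma+\int_\R\int_{Z_c}(1-t)\,\gamma\,dc.
\]
The last term is non-negative because the cylinders $Z_c$ are $K$-holomorphic. The next theorem shows that a formula of this shape holds for arbitrary endpoints. A \emph{positive current} is a continuous linear functional on real $(1,1)$-forms for $K$ that is non-negative on semi-positive forms. Thus, it is a superposition of imaginary special tangent planes, and its mass is its value on $\beta$.

\begin{thm}\label{thm:current}
Let $(\Lambda_t)_t$ be an exact isotopy with $\Lambda_0$ and $\Lambda_1$ positive. There exist a measurable function $h:\Lambda_0\to[c_-,c_+]$ and a positive current $T$ such that
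\[
\CC_\gamma=\int_{\Lambda_0}h\gamma+T(\gamma)
\]
for every closed real $(1,1)$-form $\gamma$. In particular, if $\Lambda_0$ is special, then $\CC(\Lambda_1)$ is the mass of $T$.
\end{thm}

The first corollary makes the Thomas-Yau uniqueness theorem~\cite{TY02} quantitative for surfaces. The second is an obstruction in the spirit of~\cite{Don05}. Let $d_H$ denote the infimum of Hofer lengths of exact isotopies with given endpoints.

\begin{cor}\label{cor:stable}
Let $\Lambda_0$ be special. Every positive $\Lambda$ Hamiltonian isotopic to $\Lambda_0$ satisfies
\[
c\,W_2(\mu_\Lambda,\mu_{\Lambda_0})^2\le\CC(\Lambda)\le\frac12d_H(\Lambda_0,\Lambda)\int_\Lambda|\imaginary\Omega|.
\]
A minimizing sequence for $\CC$ on which $\cos\theta$ has a uniform positive lower bound converges to $\Lambda_0$ in the sense of currents.
\end{cor}

\begin{cor}\label{cor:obstruction}
Let $\int_{\Lambda_0}\beta=0$ and $\kappa>0$. Suppose there are exact isotopies from $\Lambda_0$ to positive Lagrangians with Hofer lengths $l_j\to\infty$ and $\CC\le-\kappa l_j$. Then $\int_\Lambda|\imaginary\Omega|\ge2\kappa$ for every $\Lambda$ Hamiltonian isotopic to $\Lambda_0$.
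\end{cor}

The proof of Theorem~\ref{thm:convex} replaces the cylinders, which are hard to construct, by closed holomorphic curves, which are plentiful. Suppose that $(X,K)$ is projective and $Z$ is a smooth hyperplane section. Then $Z$ is Lagrangian for $\omega$. Lemma~\ref{lem:PL} expresses $\CC_\gamma$ in terms of the values of $h_t$ on $Z\cap\Lambda_t$. Proposition~\ref{prop:det} identifies this expression with the valuation of the determinant of the continuation map from the Floer complex of $(Z,\Lambda_0)$ to that of $(Z,\Lambda_1)$. The main observation is that for positive $\Lambda_1$ the latter complex occupies only two degrees. Hence, all its finite bars contribute to the determinant with the same sign. Averaging over $Z$ gives~\eqref{eq:convex} up to an error, controlled by the failure of $\gamma$ to calibrate $\Lambda_0$ and $\Lambda_1$. Finally, Lemma~\ref{lem:flatten} makes this error arbitrarily small by a change of K\"ahler form that leaves both sides of~\eqref{eq:convex} unchanged.

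Several ingredients have precedents. Phase bounds restrict Floer degrees in~\cite{TY02}, and hyperk\"ahler rotation is applied to Floer theory in~\cite{SV19}. Torsion of Floer complexes is studied in~\cite{Lee01,Sul02}, their barcodes in~\cite{UZ16}, and bars are bounded through Crofton's formula in~\cite{CGG24}. Our use of ample curves was suggested by the construction of divisors avoiding a Lagrangian~\cite{DS95,AGM01} and by Faltings' cohomological test for semistability~\cite{Fal93}. Sections of a line bundle for the original complex structure $J$ are used to study positive Lagrangians in~\cite{SYa26}.

\subsection{Directions for future research}
Our results are confined to Ricci-flat surfaces, and they do not produce geodesics. In particular, Question~1.6 of~\cite{SYweb} on extending the webbing is not answered here.

\subsubsection{From currents to webbings}
The pair $(h,T)$ of Theorem~\ref{thm:current} comes from the Hahn-Banach theorem, and we claim neither uniqueness nor regularity.

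\begin{qu}
Can $T$ be taken to be a weighted average of holomorphic curves with boundary on $\Lambda_0\cup\Lambda_1$? Can $\|h\|_{L^2(\mu_{\Lambda_0})}$ be bounded by length in Solomon's metric?
\end{qu}

\subsubsection{Other Calabi-Yau manifolds}
Ricci flatness is used only to provide a holomorphic symplectic form with real part $\omega$ for which $\beta$ is K\"ahler. For a general K\"ahler form $\omega$, finding one is a case of Donaldson's Calabi-Yau problem~\cite{Don06}. In complex dimension $n\geq 3$, the Floer complex of an imaginary special Lagrangian and a positive Lagrangian can occupy $n$ degrees, and a new idea is needed.

\subsection{Outline}
Section~\ref{sec:background} fixes conventions and recalls the Floer theory we use. Section~\ref{sec:det} computes the determinant of a continuation map and bounds it from below. Section~\ref{sec:average} averages over hyperplane sections. Section~\ref{sec:excess} removes the error term and proves Theorems~\ref{thm:convex} and~\ref{thm:current}. Section~\ref{sec:special} proves Theorem~\ref{thm:min}.

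\section{Background}\label{sec:background}
\subsection{Holomorphic symplectic surfaces}
The proof of Theorem~\ref{thm:convex} involves deforming the structure on $X$, so we record what is needed.

\begin{dfn}
A \emph{symplectic K\"ahler structure} on $X$ is a triple $(K,\Theta,\gamma)$, where $K$ is a complex structure, $\Theta=\omega+i\alpha$ is a nowhere vanishing holomorphic $2$-form, and $\gamma$ is a K\"ahler form. Lagrangians and exact isotopies are taken with respect to $\omega$.
\end{dfn}

We prove~\eqref{eq:convex} for every symplectic K\"ahler structure. Write $d^cG=-dG\circ K$, so that $dd^c=2i\partial\bar\partial$.

\begin{lemma}\label{lem:stokes}
For $G\in C^\infty(X)$ and any exact isotopy,
\[
\int_{\Lambda_1}G\alpha-\int_{\Lambda_0}G\alpha=-\int_0^1\!\!\int_{\Lambda_t}dh_t\wedge d^cG\,dt=\CC_{dd^cG}.
\]
\end{lemma}
\begin{proof}
Define $\xi$ by $i_\xi\omega=dG$. Since $\Theta$ has type $(2,0)$, we have $i_\xi\alpha=d^cG$ and $\omega\wedge\alpha=0$. Contracting the last identity with $\xi$ gives $d(G\alpha)=-\omega\wedge d^cG$. A parameterization $\Psi:[0,1]\times\Lambda_0\to X$ of the isotopy satisfies $\Psi^*\omega=dt\wedge dh_t$. Now apply Stokes' theorem, first on $[0,1]\times\Lambda_0$ and then on each $\Lambda_t$.
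\end{proof}

\subsection{Gradings}
Let $\hat\gamma$ be the pointwise positive multiple of $\gamma$ with $\hat\gamma^2=\omega^2$. Each tangent space has $K$-linear coordinates $w_1=x_1+iy_2$, $w_2=y_1+ix_2$ in which $\Theta=dw_1\wedge dw_2$ and $\hat\gamma=dx_1\wedge dy_2+dy_1\wedge dx_2$. With $z_j=x_j+iy_j$, we get
\[
\omega=dx_1\wedge dy_1+dx_2\wedge dy_2,\qquad\alpha+i\hat\gamma=dz_1\wedge dz_2.
\]
So, $\alpha+i\hat\gamma$ is a complex volume form for an $\omega$-compatible almost complex structure. A \emph{grading} of a Lagrangian $\Lambda$ is a continuous real lift $\theta$ of the argument of $(\alpha+i\hat\gamma)|_\Lambda$. A $\gamma$-admissible Lagrangian has a grading with values in $(-\pi,\pi)$. Given an exact isotopy with $\Lambda_1$ admissible, we use this grading on $\Lambda_1$ and extend it continuously to all $\Lambda_t$. Admissibility is an open condition on the Lagrangian and the structure.

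A smooth connected $K$-holomorphic curve $Z$ is Lagrangian, and we give it the grading $\pi/2$. Suppose a graded Lagrangian $\Lambda$ meets $Z$ transversally at $x$. With respect to the $z$ coordinates, there is a unitary oriented basis $e_1,e_2$ of $T_xZ$ such that $e^{ib_1}e_1$ and $e^{ib_2}e_2$ span $T_x\Lambda$, where $b_1,b_2\in(0,\pi)$. The \emph{Maslov index} of $x$ is the integer
\[
m(x)=\frac1\pi\Big(b_1+b_2+\frac\pi2-\theta(x)\Big).
\]
Let $\varepsilon(x)=\pm1$ denote the sign of the intersection at $x$.

\begin{lemma}\label{lem:index}
We have $\varepsilon(x)=(-1)^{m(x)+1}$. If $|\theta(x)|<\pi$ and $m(x)\notin\{1,2\}$, then $\varepsilon(x)\gamma|_{T_x\Lambda}<0$. If $|\theta(x)|<\pi/2$, then $m(x)\in\{1,2\}$.
\end{lemma}
\begin{proof}
The form $dz_1\wedge dz_2$ takes the value $e^{i(b_1+b_2+\pi/2)}=(-1)^{m(x)}e^{i\theta(x)}$ on the basis $e^{ib_1}e_1,e^{ib_2}e_2$. So, this basis has orientation $(-1)^{m(x)}$. The basis $e_1,e_2,e^{ib_1}e_1,e^{ib_2}e_2$ of $T_xX$ is oriented like $e_1,e_2,ie_1,ie_2$, that is, negatively. This gives the sign.

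Next, $\pi/2-\theta(x)<\pi m(x)<5\pi/2-\theta(x)$, which gives the last claim. If $|\theta(x)|<\pi$, there are two further possibilities. Either $m(x)=0$ and $\theta(x)>\pi/2$, or $m(x)=3$ and $\theta(x)<-\pi/2$. In both cases, $\varepsilon(x)$ and $\sin\theta(x)$ have opposite signs.
\end{proof}

\subsection{Floer complexes}
Let $\F$ be the Novikov field of sums $\sum_ia_iq^{\lambda_i}$ with $a_i\in\mathbb Z/2$ and real exponents $\lambda_i\to\infty$. Let $\val$ be the least exponent, and let $R=\{\val\ge0\}$. A \emph{complex} will mean a $\mathbb Z$-graded cochain complex of free $R$-modules of finite total rank.

\begin{dfn}
Let $C,C'$ be complexes and let $c_-\le c_+$. A chain map $f:C\otimes\F\to C'\otimes\F$ is a \emph{$(c_-,c_+)$-equivalence} if there is a chain map $f'$ in the opposite direction with the following properties. The maps $q^{c_+}f$ and $q^{-c_-}f'$ are defined over $R$, and both of their composites are homotopic over $R$ to multiplication by $q^{c_+-c_-}$.
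\end{dfn}

Let $Z$ be a curve as above and let $(\Lambda_t)_t$ be a graded exact isotopy. A time $t$ is \emph{regular} if $\Lambda_t$ is transverse to $Z$. The following proposition collects standard properties of Floer theory for graded Lagrangian surfaces. See~\cite[Section~5]{Sei00} and~\cite[Section~8c]{Sei15} for the construction, and~\cite{Che00} for the energy estimates.

\begin{prop}\label{prop:floer}
For regular $t$ there is a complex $C_t$ with basis $Z\cap\Lambda_t$, graded by $m$. For regular $a\le b$ there are continuation maps $f_{ab}:C_a\otimes\F\to C_b\otimes\F$ with the following properties.
\begin{enumerate}[(a)]
\item\label{it:equiv} The map $f_{ab}$ is a $\big(\int_a^b\min h_t\,dt,\int_a^b\max h_t\,dt\big)$-equivalence. On cohomology, $f_{bc}f_{ab}=f_{ac}$. This includes the case $a=b$ with different auxiliary choices on the two sides.
\item\label{it:near} Suppose $a\le b$ are sufficiently close to a regular time. Identify the bases of $C_a$ and $C_b$ by following the intersection points $x_t\in Z\cap\Lambda_t$. For suitable auxiliary choices, the matrix of $f_{ab}$ is $D(1+N)$. Here, $D$ is diagonal with entries $q^{-\int_a^bh_t(x_t)dt}$, and the entries of $N$ have positive valuation.
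\end{enumerate}
\end{prop}

Since signs matter below, we recall the construction. Simple holomorphic disks on a graded Lagrangian surface have expected dimension $-1$, and simple spheres have expected dimension $-2$. So, $Z$ and $\Lambda_0$ each admit an $\omega$-compatible almost complex structure with no non-constant disks or spheres~\cite[Lemma~8.4]{Sei15}. Transport the structure of $\Lambda_0$ to $\Lambda_t$ by a Hamiltonian flow inducing the isotopy. For $\tau:\R\to[0,1]$ constant near $\pm\infty$, consider maps $u:\R\times[0,1]\to X$ with
\[
\partial_su+J_{s,r}\partial_ru=0,\qquad u(s,0)\in Z,\qquad u(s,1)\in\Lambda_{\tau(s)}.
\]
The family $J_{s,r}$ agrees with the chosen structures along the boundary and is otherwise generic. Then no disks bubble, and spheres bubble only in codimension two. The input of $u$ is at $s=-\infty$, and $u$ is counted with weight $q^{E(u)}$, where
\[
E(u)=\int u^*\omega-\int_\R\tau'(s)\,h_{\tau(s)}(u(s,1))\,ds.
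\]
By Stokes' theorem, $E$ is a homotopy invariant. Constant $\tau$ gives the differential. It raises $m$ by one: if $\Lambda_t$ is locally the graph of $d\phi$ over $Z$, then $m$ is the Morse index of $\phi$ plus a constant, and thin strips follow the upward gradient flow. Increasing and decreasing $\tau$ give $f_{ab}$ and $f_{ab}'$, and functions $\tau$ that go out and return give the homotopies. The bounds in~\ref{it:equiv} follow from $\int u^*\omega\ge0$.

For~\ref{it:near}, take all auxiliary choices close to those at the regular time. Constant strips are regular. By Gromov compactness, there is $\eta>0$ such that the only solutions of index zero with $E<\eta$ are their deformations, one for each intersection point. Such a solution is homotopic to $(s,r)\mapsto x_{\tau(s)}$, which has zero area. So, it has $E=-\int_a^bh_t(x_t)\,dt$, and this is less than $\eta/2$ in absolute value when $b-a$ is small.

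\section{Determinants of continuation maps}\label{sec:det}
\subsection{Complexes over the Novikov ring}
Matrices over the valuation ring $R$ have a Smith normal form. So, a finitely presented torsion module is a sum $\bigoplus_iR/q^{\lambda_i}$. Its \emph{length} $\len=\sum_i\lambda_i$ is additive in exact sequences. Kernels and cokernels of maps between finitely presented modules are again finitely presented.

For a complex $C$, let $\ell_j(C)$ be the length of the torsion submodule of $H^j(C)$. This is the total length of the finite bars ending in degree $j$. The quotient of $H^j(C)$ by its torsion is a lattice in $H^j(C)\otimes\F$.

\begin{dfn}
For a quasi-isomorphism $f:C\otimes\F\to C'\otimes\F$, let $v_j(f)$ be the valuation of the determinant of $H^j(f)$ with respect to bases of these lattices. Define
\[
\delta(f)=\sum_j(-1)^j\big(v_j(f)+\ell_j(C')-\ell_j(C)\big).
\]
\end{dfn}

The number $\delta(f)$ depends on $f$ only through the induced map on cohomology, and it is additive under composition.

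\begin{lemma}\label{lem:iso}
If $f$ is an isomorphism of complexes over $\F$, with components $f^j$, then $\delta(f)=\sum_j(-1)^j\val\det f^j$, computed in $R$-bases of $C^j$ and $C'^j$.
\end{lemma}
\begin{proof}
Multiplying $f$ by $q^c$ adds $c\,\chi(C)$ to both sides, so we may assume $f$ is defined over $R$. Its cokernel is a complex of torsion modules, of length $\val\det f^j$ in degree $j$. By the long exact sequence,
\[
\sum_j(-1)^j\val\det f^j=\sum_j(-1)^j\big(\len\coker H^j(f)-\len\ker H^j(f)\big).
\]
Apply the snake lemma to the torsion submodules of $H^j(C),H^j(C')$ and their free quotients. It shows that the $j$th bracket equals $v_j(f)+\ell_j(C')-\ell_j(C)$.
\end{proof}

\begin{lemma}\label{lem:algebra}
Let $f$ be a $(c_-,c_+)$-equivalence from $C$ to $C'$.
\begin{enumerate}[(a)]
\item\label{it:small} We have $|\delta(f)|\le\max(|c_-|,|c_+|)(\operatorname{rank}C+\operatorname{rank}C')$.
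\item\label{it:lower} Let $n^+$ and $n^-$ be the total ranks of $C$ in odd and even degrees respectively. Let $n^*$ be the total rank of $C'$ in degrees other than $1$ and $2$. Then
\[
\delta(f)\ge c_-n^+-c_+n^--(c_+-c_-)n^*.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Delta=c_+-c_-$ and $b_j=\dim H^j(C)\otimes\F$. Let $r_j,r_j'$ be the ranks of the differentials of $C,C'$ into degree $j$. The maps $q^{c_+}H^j(f)$ and $q^{-c_-}H^j(f)^{-1}$ respect the lattices, so
\begin{equation}\label{eq:v}
-c_+b_j\le v_j(f)\le-c_-b_j.
\end{equation}
Let $M,M'$ be the torsion submodules of $H^j(C),H^j(C')$. Multiplication by $q^\Delta$ on $M$ factors through $M'$, so $\len(q^\Delta M)\le\len M'$. Also, $M$ has at most $r_j$ cyclic summands, so $\len(M/q^\Delta M)\le\Delta r_j$. Together with the same argument for $M'$, this gives
\begin{equation}\label{eq:l}
-\Delta r_j\le\ell_j(C')-\ell_j(C)\le\Delta r_j'.
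\end{equation}
Part~\ref{it:small} follows, because $\operatorname{rank}C=\sum_j(b_j+2r_j)$, and likewise for $C'$.

For~\ref{it:lower}, use the left sides of~\eqref{eq:v} and~\eqref{eq:l} for even $j$ and the right sides for odd $j$. We get
\[
\delta(f)\ge c_-\sum_{j\text{ odd}}b_j-c_+\sum_{j\text{ even}}b_j-\Delta\sum_jr_j-\Delta\sum_{j\text{ odd}}r_j'.
\]
The first three terms add up to $c_-n^+-c_+n^-$. Finally, $r_j'\le\operatorname{rank}C'^{j-1}$ for odd $j\le1$, and $r_j'\le\operatorname{rank}C'^j$ for odd $j\ge3$. So, the last sum is at most $n^*$.
\end{proof}

\subsection{Variation along an isotopy}
Call an exact isotopy \emph{generic} for $Z$ if $0$ and $1$ are regular times, its parameterization $\Psi$ is transverse to $Z$, and $t$ is a Morse function on the curve $\Psi^{-1}(Z)$. Then all but finitely many times are regular, and the cardinality of $Z\cap\Lambda_t$ is bounded. In a local polarization transverse to both $Z$ and $\Lambda_t$, this is the usual birth-death condition on a path of functions. So, any exact isotopy whose endpoints are transverse to $Z$ is a smooth limit of generic ones with the same endpoints. For a generic isotopy, put
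\[
I_Z=\int_0^1\sum_{x\in Z\cap\Lambda_t}\varepsilon(x)h_t(x)\,dt.
\]

\begin{prop}\label{prop:det}
For a generic graded exact isotopy, $\delta(f_{01})=I_Z$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:floer}\ref{it:equiv} and Lemma~\ref{lem:algebra}\ref{it:small} with $c_\pm=0$, the number $\delta(f_{ab})$ is independent of auxiliary choices. It is additive under subdivision of $[a,b]$. For $a,b$ near a regular time, Proposition~\ref{prop:floer}\ref{it:near} and Lemmas~\ref{lem:iso} and~\ref{lem:index} give
\[
\delta(f_{ab})=-\sum_{x}(-1)^{m(x)}\int_a^bh_t(x_t)\,dt=\int_a^b\sum_x\varepsilon(x_t)h_t(x_t)\,dt.
\]
Hence, this holds on any interval of regular times. By Lemma~\ref{lem:algebra}\ref{it:small}, we have $\delta(f_{ab})=O(b-a)$ as $[a,b]$ shrinks to one of the finitely many other times. The proposition follows.
\end{proof}

\section{Averaging over hyperplane sections}\label{sec:average}
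\subsection{A single curve}
Suppose $\gamma$ is the curvature form of a Hermitian holomorphic line bundle on $(X,K)$, and $\sigma$ is a holomorphic section that vanishes transversally along a connected curve $Z$. The normalization is $dd^c\log|\sigma|=2\pi[Z]-\gamma$.

\begin{lemma}\label{lem:PL}
For an exact isotopy generic for $Z$,
\[
\CC_\gamma=2\pi I_Z+\int_{\Lambda_0}\log|\sigma|\,\alpha-\int_{\Lambda_1}\log|\sigma|\,\alpha.
\]
\end{lemma}
\begin{proof}
Let $\zeta=d^c\log|\sigma|=\imaginary(\nabla\sigma/\sigma)$. By transversality, $\Psi^*\zeta$ is integrable on $[0,1]\times\Lambda_0$, and $\log|\sigma|$ is integrable on $\Lambda_0$ and $\Lambda_1$. Apply Lemma~\ref{lem:stokes} to $G=\frac12\log(|\sigma|^2+\epsilon)$, for which $d^cG=|\sigma|^2\zeta/(|\sigma|^2+\epsilon)$. Dominated convergence gives
\[
\int_{\Lambda_1}\log|\sigma|\,\alpha-\int_{\Lambda_0}\log|\sigma|\,\alpha=-\int_0^1\!\!\int_{\Lambda_t}dh_t\wedge\zeta\,dt.
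\]
Let $t$ be regular. We have $d\zeta=-\gamma$ away from $Z$, and the integral of $\zeta$ over a small circle in $\Lambda_t$ about $x\in Z\cap\Lambda_t$ tends to $2\pi\varepsilon(x)$. So, by Stokes' theorem,
\[
-\int_{\Lambda_t}dh_t\wedge\zeta=2\pi\sum_x\varepsilon(x)h_t(x)-\int_{\Lambda_t}h_t\gamma.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:single}
Consider an exact isotopy with $\Lambda_1$ admissible and both endpoints transverse to $Z$. Let $n^-$ be the number of points of $Z\cap\Lambda_0$ with $\varepsilon=-1$. Let $n^*$ be the number of points $x\in Z\cap\Lambda_1$ with $\varepsilon(x)\gamma|_{T_x\Lambda_1}<0$. Then
\[
\CC_\gamma\ge c_-\int_{\Lambda_0}\gamma-2\pi(c_+-c_-)(n^-+n^*)+\int_{\Lambda_0}\log|\sigma|\,\alpha-\int_{\Lambda_1}\log|\sigma|\,\alpha.
\]
\end{cor}
\begin{proof}
By continuity, we may assume the isotopy is generic. By Lemma~\ref{lem:index}, the generators of $C_0$ of odd degree are the $n^+$ positive intersection points, and at most $n^*$ generators of $C_1$ lie outside degrees $1$ and $2$. Now combine Lemma~\ref{lem:PL}, Proposition~\ref{prop:det} and Lemma~\ref{lem:algebra}\ref{it:lower}, and use $2\pi(n^+-n^-)=\int_{\Lambda_0}\gamma$.
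\end{proof}

\begin{rem}
Suppose $C_0\otimes\F$ is acyclic. Then the same three results show that, up to a constant, the value of $\CC_\gamma$ at a positive Lagrangian $\Lambda$ transverse to $Z$ is
\[
2\pi\cdot(\text{total length of the Floer bars of }(Z,\Lambda))-\int_\Lambda\log|\sigma|\,\alpha.
\]
In particular, $\CC_\gamma$ is bounded below on positive Lagrangians.
\end{rem}

\subsection{The area excess}
Let $\Lambda\subset X$ be a closed oriented surface, and let $dA$ be the area form induced by the K\"ahler metric of $\gamma$. Write $\gamma|_\Lambda=a\,dA$. By Wirtinger's inequality, $|a|\le1$, with equality exactly where $T\Lambda$ is a complex line. Define the \emph{area excess} by
\[
e_\gamma(\Lambda)=\int_\Lambda(1-|a|)\,dA.
\]
The following is a version of Crofton's formula.

\begin{lemma}\label{lem:crofton}
Let $X\subset\PP^N$, and let $\gamma$ be the curvature form of the Fubini-Study metric on $\mathcal O(1)$. Let $\sigma$ be a standard complex Gaussian section of $\mathcal O(1)$ on $\PP^N$. For a Borel set $B\subset\Lambda$, the expected number of zeros of $\sigma|_\Lambda$ in $B$ with sign $\pm1$ is
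\[
\frac1{2\pi}\int_B\Big(\frac{1\pm a}2\Big)^2dA.
\]
\end{lemma}
\begin{proof}
At each point $x$, the value $\sigma(x)$ and the derivative $\xi=\nabla\sigma(x)$ are independent. Up to a universal scale, $\xi$ is a standard Gaussian complex linear functional. By the Kac-Rice formula~\cite[Chapter~6]{AW09}, the density of zeros of sign $\pm1$ is a universal constant times the expectation of the positive or negative part of the Jacobian of $\xi|_{T_x\Lambda}$.

An oriented orthonormal basis of $T_x\Lambda$ has the form $u$, $aKu+\sqrt{1-a^2}\,w$, with $u,w$ unitary. The Jacobian is therefore
\[
a|\xi(u)|^2+\sqrt{1-a^2}\,\imaginary\big(\overline{\xi(u)}\xi(w)\big).
\]
This Hermitian form has eigenvalues $p_+$ and $-p_-$, where $p_\pm=(1\pm a)/2$. So, the Jacobian is distributed as $p_+Y_+-p_-Y_-$, with $Y_\pm$ independent exponential variables of mean one. Its positive and negative parts have expectations $p_\pm^2/(p_++p_-)=p_\pm^2$. The universal constant is $1/2\pi$, because a projective line has area $2\pi$ and contains one zero.
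\end{proof}

To treat irrational K\"ahler classes, we deform the whole structure.

\begin{lemma}\label{lem:deform}
Let $\Lambda$ be Lagrangian, and suppose $[\gamma]$ is not a real multiple of a rational class. There are symplectic K\"ahler structures $(K_j,\Theta_j,\gamma_j)$ converging smoothly to $(K,\Theta,\gamma)$ such that $[\gamma_j]$ is rational and $\real\Theta_j|_\Lambda=0$.
\end{lemma}
\begin{proof}
Let $\lambda\in H^2(X;\R)$ be Poincar\'e dual to $\Lambda$. The class $[\gamma]$ is not in the span of $\lambda$, and $[\omega]$ is orthogonal to both under the intersection form. So, we can choose rational classes $k_j\to[\gamma]$ and real classes $a_j\to[\omega]$ with $a_j\cdot k_j=a_j\cdot\lambda=0$. Projecting $[\alpha]$ to the orthogonal complement of $a_j,k_j$ and rescaling gives classes $b_j\to[\alpha]$ with $b_j\cdot a_j=b_j\cdot k_j=0$ and $b_j^2=a_j^2$.

By the local Torelli theorem for K3 surfaces~\cite[Chapter~VIII]{BHPV}, or by linear algebra for tori, there are complex structures $K_j\to K$ with holomorphic $2$-forms $\Theta_j\to\Theta$ in the classes $a_j+ib_j$. The class $k_j$ is orthogonal to $[\Theta_j]$, so it has type $(1,1)$ for $K_j$. By Kodaira-Spencer stability~\cite{KS60}, there are K\"ahler forms for $K_j$ converging to $\gamma$. Adding harmonic $(1,1)$-forms that tend to zero, we obtain K\"ahler forms $\gamma_j\to\gamma$ in the classes $k_j$.

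Let $\omega_j=\real\Theta_j$. The form $\omega_j|_\Lambda$ tends to zero and has integral zero. So, it is the restriction of $d\eta_j$ for $1$-forms $\eta_j\to0$ on $X$. Moser's argument gives diffeomorphisms converging to the identity that pull back $\omega_j$ to $\omega_j-d\eta_j$. Pull back the structures by these diffeomorphisms.
\end{proof}

\begin{prop}\label{prop:excess}
For any symplectic K\"ahler structure and any exact isotopy with $\Lambda_1$ admissible,
\begin{equation}\label{eq:excess}
\CC_\gamma\ge c_-\int_{\Lambda_0}\gamma_+-c_+\int_{\Lambda_0}\gamma_--\frac{c_+-c_-}4\big(e_\gamma(\Lambda_0)+e_\gamma(\Lambda_1)\big).
\end{equation}
\end{prop}
\begin{proof}
First, let $X\subset\PP^N$ and $\gamma$ be as in Lemma~\ref{lem:crofton}. By the theorems of Bertini and Sard, the zero set of $\sigma$ in $X$ is almost surely a smooth connected curve transverse to $\Lambda_0$ and $\Lambda_1$. Take the expectation of the inequality of Corollary~\ref{cor:single}. The expectation of $\log|\sigma(x)|$ is finite and independent of $x$, and $\int_{\Lambda_0}\alpha=\int_{\Lambda_1}\alpha$. So, the logarithmic terms cancel. We have
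\[
\Big(\frac{1-a}2\Big)^2=\max(-a,0)+\Big(\frac{1-|a|}2\Big)^2,\qquad\Big(\frac{1-|a|}2\Big)^2\le\frac{1-|a|}4.
\]
Thus, Lemma~\ref{lem:crofton} gives
\[
2\pi\,\EE n^-\le\int_{\Lambda_0}\gamma_-+\frac14e_\gamma(\Lambda_0),\qquad2\pi\,\EE n^*\le\frac14e_\gamma(\Lambda_1),
\]
and~\eqref{eq:excess} follows.

Next, let $[\gamma]$ be a real multiple of a rational class. Then a positive multiple of $\gamma$ is the curvature form of a Hermitian holomorphic line bundle. By Tian's theorem~\cite{Tia90}, $\gamma$ is a uniform limit of positive multiples of Fubini-Study forms pulled back by projective embeddings. Both sides of~\eqref{eq:excess} are homogeneous of degree one and continuous in $\gamma$, and admissibility is open. So, \eqref{eq:excess} holds for $\gamma$.

In the remaining case, apply Lemma~\ref{lem:deform} to $\Lambda_0$. Extend $h_t$ to a smooth family of functions $H_t$ on $X$, and move $\Lambda_0$ by the Hamiltonian flow of $H_t$ with respect to $\real\Theta_j$. The resulting exact isotopies converge smoothly to the given one. For large $j$, their endpoints are admissible and they satisfy~\eqref{eq:excess}. Now let $j\to\infty$.
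\end{proof}

\section{The convexity inequality}\label{sec:excess}
\subsection{Removing the excess}
Along a totally real surface, the induced metric can be shrunk without changing the restriction of the K\"ahler form.

\begin{lemma}\label{lem:flatten}
Let $\Lambda_0,\Lambda_1\subset X$ be closed oriented embedded surfaces that intersect transversally, and let $\epsilon>0$. There is $\psi\in C^\infty(X)$ such that $\psi$ and $d\psi$ vanish at all points of $\Lambda_0\cup\Lambda_1$, the form $\gamma'=\gamma+dd^c\psi$ is K\"ahler, and $e_{\gamma'}(\Lambda_i)<\epsilon$ for $i=0,1$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be one of the two surfaces. Let $U\subset\Lambda$ be the open set of points where $|a|<1$ that do not lie on the other surface. Choose a compactly supported smooth function $p$ on $U$ such that
\[
1+p>|a|\quad\text{on }U,\qquad\int_U(1+p-|a|)\,dA<\epsilon.
\]
This is possible since $|a|-1$ is continuous and negative on $U$. Over $U$, we have $TX=T\Lambda\oplus KT\Lambda$. So, the map $(x,y)\mapsto\exp_x(Ky)$, with $y\in T_x\Lambda$ small, gives tubular coordinates near the support of $p$. Let $S$ be the metric on $\Lambda$ induced by $\gamma$, and put
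\[
Q(x,y)=\tfrac12\,p(x)S_x(y,y).
\]
Along $\Lambda$, for $v,v'\in T\Lambda$, we have $dd^cQ(v,v')=0$ and $dd^cQ(v,Kv')=pS(v,v')$. An $S$-orthonormal basis of $T_x\Lambda$ is a complex basis of $T_xX$. In this basis, the Hermitian matrix of $\gamma+dd^cQ$ has diagonal entries $1+p$ and off-diagonal entries $\pm ia$. Hence, $\gamma+dd^cQ$ is uniformly positive near the support of $p$, and it induces the area form $(1+p)\,dA$ on $\Lambda$.

For $\nu>0$, choose a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[\nu,\infty)$, with $r|\chi'(r)|+r^2|\chi''(r)|\le\nu$. A sufficiently slowly varying function of $\log r$ will do. Put $\psi_\Lambda=\chi(|y|)Q$. Since $Q=O(|y|^2)$ and $dQ=O(|y|)$,
\[
\gamma+dd^c\psi_\Lambda=(1-\chi)\gamma+\chi\,(\gamma+dd^cQ)+O(\nu).
\]
This is positive for small $\nu$. The resulting excess of $\Lambda$ is $\int_U(1+p-|a|)\,dA$, because $|a|=1$ on $\Lambda\setminus U$ outside a finite set. For small $\nu$, the supports of $\psi_{\Lambda_0}$ and $\psi_{\Lambda_1}$ are disjoint, and each misses the other surface. Take $\psi=\psi_{\Lambda_0}+\psi_{\Lambda_1}$.
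\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Both sides of~\eqref{eq:convex} depend continuously on the isotopy, and admissibility is open. So, we may assume that $\Lambda_1$ is transverse to $\Lambda_0$. Let $\psi$ and $\gamma'$ be as in Lemma~\ref{lem:flatten}. Since $d^c\psi$ vanishes along $\Lambda_i$, we have $\gamma'|_{\Lambda_i}=\gamma|_{\Lambda_i}$. In particular, $\Lambda_1$ is $\gamma'$-admissible. Since $\psi$ vanishes on $\Lambda_i$, Lemma~\ref{lem:stokes} gives $\CC_{\gamma'}=\CC_\gamma$. Proposition~\ref{prop:excess} for $\gamma'$ therefore yields
\[
\CC_\gamma\ge c_-\int_{\Lambda_0}\gamma_+-c_+\int_{\Lambda_0}\gamma_--\frac\epsilon2(c_+-c_-).
\]
Let $\epsilon\to0$. Inequality~\eqref{eq:hofer} is the case $\gamma=\beta$, since $\int\beta_+=\int\beta_-=\frac12\int|\beta|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obstruction}]
Precede each of the given isotopies by a fixed isotopy from $\Lambda$ to $\Lambda_0$. This changes $\CC$ and the Hofer length by constants. Apply~\eqref{eq:hofer}, divide by $l_j$, and let $j\to\infty$.
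\end{proof}

\subsection{The positive current}
\begin{proof}[Proof of Theorem~\ref{thm:current}]
Let $V$ be the vector space of smooth closed real $(1,1)$-forms. Give its algebraic dual $V'$ the topology of pointwise convergence, so the continuous linear functionals on $V'$ are the evaluations at elements of $V$. The functionals $\gamma\mapsto\int_{\Lambda_0}h\gamma$ with $c_-\le h\le c_+$ form a compact convex set $B\subset V'$. The restrictions of positive currents form a convex cone $P\subset V'$. This cone is closed, since $\beta\in V$ and positive currents of bounded mass form a weakly compact set. So, $B+P$ is closed and convex.

Suppose the functional $\gamma\mapsto\CC_\gamma$ is not in $B+P$. By the Hahn-Banach theorem, there is $\gamma\in V$ with
\[
\CC_\gamma<\inf_{\phi\in B+P}\phi(\gamma).
\]
The infimum is finite, so every positive current is non-negative on $\gamma$. Testing with currents supported at a point shows that $\gamma$ is semi-positive. Thus, the infimum equals $c_-\int_{\Lambda_0}\gamma_+-c_+\int_{\Lambda_0}\gamma_-$. For small $\epsilon>0$, the K\"ahler form $\gamma+\epsilon\beta$ then violates Theorem~\ref{thm:convex}, a contradiction. The last claim follows by taking $\gamma=\beta$.
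\end{proof}

\section{Special Lagrangians as minimizers}\label{sec:special}
Throughout this section, $\Lambda_0$ is special. By Theorem~\ref{thm:convex}, we have $\CC\ge0$ on any exact isotopy from $\Lambda_0$ to a $\beta$-admissible Lagrangian. Applying this to a loop based at $\Lambda_0$ and to its reverse shows that $\CC$ vanishes on such loops. So, $\CC(\Lambda)$ depends only on $\Lambda$.

\begin{lemma}\label{lem:test}
Let $G\in C^\infty(X)$ satisfy $\hess G\le g$, and suppose $dG$ vanishes on the normal bundle of $\Lambda_0$. For every positive $\Lambda$ Hamiltonian isotopic to $\Lambda_0$,
\[
\int G\,d\mu_\Lambda-\int G\,d\mu_{\Lambda_0}\le4\,\CC(\Lambda).
\]
\end{lemma}
\begin{proof}
We have $dd^cG(v,Kv)=\hess G(v,v)+\hess G(Kv,Kv)\le2|v|^2$. So, the form $\gamma=\beta-\frac14dd^cG$ is K\"ahler. Since $\beta|_{\Lambda_0}=0$, the complex structure $K$ carries $T\Lambda_0$ to the normal bundle. Thus, $d^cG$ pulls back to zero on $\Lambda_0$, and $\gamma|_{\Lambda_0}=0$. Theorem~\ref{thm:convex} gives $\CC_\gamma\ge0$. By Lemma~\ref{lem:stokes}, this is the claim.
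\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
We begin with~\ref{it:tal}. Let $A$ denote constants that depend only on $X$ and $\Lambda_0$, and let $d$ be the distance to $\Lambda_0$. Choose a smooth function on $X$ that equals $d^2$ near $\Lambda_0$ and is positive elsewhere. Lemma~\ref{lem:test} applies to a small multiple of it and gives
\begin{equation}\label{eq:dist}
\int d^2\,d\mu_\Lambda\le A\,\CC(\Lambda).
\end{equation}
Let $\Pi:X\to\Lambda_0$ be a Borel nearest point map, and let $\nu=\Pi_*\mu_\Lambda$. By~\eqref{eq:dist}, we have $W_2(\mu_\Lambda,\nu)^2\le A\,\CC(\Lambda)$. It remains to bound $W_2(\nu,\mu_{\Lambda_0})$.

Let $d_0$ be the intrinsic distance of $\Lambda_0$, which is at least the distance in $X$. By Kantorovich duality~\cite[Theorem~5.10]{Vil09}, there are continuous functions $\phi,\phi^*$ on $\Lambda_0$ such that $\phi(x)=\min_y(d_0(x,y)^2-\phi^*(y))$ and
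\[
W_2(\nu,\mu_{\Lambda_0})^2\le\int\phi\,d\nu+\int\phi^*d\mu_{\Lambda_0}\le\int\phi\,d\nu-\int\phi\,d\mu_{\Lambda_0}.
\]
The second inequality uses $\phi^*\le-\phi$. The formula for $\phi$ shows that it is Lipschitz and semiconcave, with constants depending only on $\Lambda_0$. After adding a constant and mollifying, it suffices to bound the right side for smooth $\phi$ with $|\phi|+|d\phi|\le A$ and $\hess\phi\le Ag$.

Choose $r>0$ such that $\Pi$ is smooth on $\{d<2r\}$. Let $\chi$ be a cutoff function supported there and equal to $1$ on $\{d\le r\}$. The function $G=\chi\cdot(\phi\circ\Pi)$ satisfies $\hess G\le Ag$. It restricts to $\phi$ on $\Lambda_0$, and its normal derivative vanishes there. By Lemma~\ref{lem:test} and~\eqref{eq:dist},
\[
\int\phi\,d\nu-\int\phi\,d\mu_{\Lambda_0}\le\int G\,d\mu_\Lambda-\int G\,d\mu_{\Lambda_0}+A\,\mu_\Lambda\{d>r\}\le A\,\CC(\Lambda).
\]
The triangle inequality for $W_2$ now gives~\ref{it:tal}.

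The inequality in~\ref{it:min} was proved above. Suppose $\Lambda$ is $\beta$-admissible and $\CC(\Lambda)=0$. Since admissibility is open, $\Lambda$ is a local minimum of $\CC$. So, $\int_\Lambda h\beta=0$ for all $h\in C^\infty(\Lambda)$, that is, $\beta|_\Lambda=0$. By admissibility, $\Lambda$ is positive. Part~\ref{it:tal} gives $\mu_\Lambda=\mu_{\Lambda_0}$, and comparing supports gives $\Lambda=\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
The lower bound is Theorem~\ref{thm:min}\ref{it:tal}. The upper bound is~\eqref{eq:hofer} applied to isotopies from $\Lambda$ to $\Lambda_0$. Along a minimizing sequence, $\CC\to0$. If $\cos\theta$ has a uniform positive lower bound, the areas are bounded, and by~\eqref{eq:dist} the area outside any neighborhood of $\Lambda_0$ tends to zero. So, every subsequential limit is an integral cycle supported in $\Lambda_0$. By the constancy theorem~\cite[4.1.31]{Fed69}, it is a multiple of $\Lambda_0$. Integrating $\alpha$ shows that the multiple is one.
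\end{proof}

\end{document}
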